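\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{Defi}[theo]{Definition}
\newtheorem{question}[theo]{Question}
\newcommand{\cqfd}{\hfill$\blacksquare$\medbreak}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Zl}{\mathbb{Z}_\ell}
\newcommand{\Gm}{\mathbb{G}_m}

\begin{document}
\title{One-cycles and the integral Tate conjecture for separably rationally connected varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the strong integral Tate conjecture for one-cycles, at all primes $\ell\neq p$, for smooth projective separably rationally connected varieties over a finite field of characteristic $p$, and for fibrations in such varieties over a curve. This gives the prime-to-$p$ part of Colliot-Th\'el\`ene's conjecture on zero-cycles for separably rationally connected varieties over global function fields which have a regular projective model. We sweep out the homology by loops of rational curves, deform these loops to an elliptic curve with transcendental $j$-invariant, and let this curve degenerate again at the other cusps.
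\end{abstract}

Let $X$ be a smooth projective geometrically connected variety of dimension $n$ over a finite field $\FF$ of characteristic $p$, let $\overline X=X_{\overline\FF}$, and let $\ell\neq p$ be a prime. The basic result on integral classes of one-cycles is due to Schoen \cite{schoen}:

\begin{theo} (Schoen 1998) Assume the Tate conjecture for divisors on all smooth projective surfaces over finite fields. Then any class in $H^{2n-2}(\overline X,\Zl(n-1))$ fixed by an open subgroup of the Galois group comes from $CH_1(\overline X)\otimes\Zl$.
\end{theo}

Arithmetic applications require cycles defined over $\FF$ itself. One is thus led to the cycle class map
\begin{equation}\label{cl}
CH_1(X)\otimes\Zl\longrightarrow H^{2n-2}(X,\Zl(n-1)),
\end{equation}
and to the following problem, known as the strong integral Tate conjecture for one-cycles (see \cite{ct}, \cite{ctsz}).

\begin{question}\label{question} Is the map (\ref{cl}) surjective?
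\end{question}

When $X$ is fibered over a curve $C$, Saito \cite{saito} and Colliot-Th\'el\`ene \cite{ct} showed that a positive answer gives a local-global principle for zero-cycles on the generic fiber, over the global field $\FF(C)$.

We consider here the smooth projective varieties which satisfy, over an algebraically closed field, the following condition:

\medskip
\noindent $(*)$ {\it Either $X$ is separably rationally connected, or $X$ maps onto a smooth projective curve with smooth and separably rationally connected generic fiber.}
\medskip

Let us recall what is known for them. Voisin \cite{voisinrc} used Schoen's theorem to deduce from the Tate conjecture that $H_2(X,\mathbb Z)$ is generated by curves when $X$ is complex and rationally connected. She proved this unconditionally for threefolds \cite{voisinthree}, and with H\"oring for Fano fourfolds \cite{hv}. Over finite fields, Tian \cite{tian}, building on his work with Koll\'ar \cite{kt}, reduced Question \ref{question} under $(*)$ to certain hypotheses on $\overline X$. He verified these for threefolds fibered in rational surfaces, and so obtained the local-global principle for geometrically rational surfaces.

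We answer Question \ref{question} under $(*)$, in every dimension and every characteristic.

\begin{theo}\label{main} If $\overline X$ satisfies $(*)$, the map (\ref{cl}) is surjective for every $\ell\neq p$.
\end{theo}

This has the following consequence, conjectured in \cite{ct}.

\begin{coro}\label{coro} Let $Y$ be a smooth projective separably rationally connected variety of dimension $d$ over $F=\FF(C)$, which has a regular projective model over $C$. Let $z_v\in CH_0(Y_{F_v})$, for $v$ a place of $F$, be a family orthogonal to ${\rm Br}\,Y$ under the Brauer--Manin pairing.

(i) For any $\ell\neq p$ and $m>0$, there is $z\in CH_0(Y)$ which has the same class as $z_v$ in $H^{2d}(Y_{F_v},\mu_{\ell^m}^{\otimes d})$ for all $v$.

(ii) If all the $z_v$ have degree $1$, then $Y$ has a zero-cycle whose degree is a power of $p$.
\end{coro}

We prove nothing at the prime $p$. The assumption on the model would follow from resolution of singularities, and we do not know how to remove it.

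The geometric statement behind these results is that Tian's hypotheses always hold. We denote by $A_1(X)$ the group of one-cycles modulo algebraic equivalence.

\begin{theo}\label{geom} Let $X$ be a smooth projective variety of dimension $n$ satisfying $(*)$ over an algebraically closed field $k$, and let $\ell$ be a prime invertible in $k$.

(i) The cycle class map $A_1(X)\otimes\Zl\rightarrow H^{2n-2}(X,\Zl(n-1))$ is bijective.

(ii) The group $H^{2n-3}(X,\Zl(n-1))$ is supported on a closed subset of dimension at most $2$.
\end{theo}

In section \ref{link} we deduce Theorem \ref{main} and Corollary \ref{coro} from Theorem \ref{geom}.

In section \ref{src} we prove Theorem \ref{geom} for separably rationally connected varieties. For a simply connected space $X$, the map $S^1\times\Omega X\rightarrow X$ is surjective on $H_2$ and $H_3$. We show that this remains true when $S^1$ is replaced by two rational curves meeting at two points. Such loops deform to maps from an elliptic curve $E$ with transcendental $j$-invariant. We then apply a specialization argument of Gabber \cite{gabber}. Colliot-Th\'el\`ene \cite{ctell} and Benoist and Ottem \cite{bo} used degenerations of this kind to find non-algebraic classes on products with $E$. Here we use the implication in the other direction: cycles on $E\times X$ produce cycles on $X$.

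In section \ref{fib} we treat fibrations over a curve, by means of a Weil restriction to $\PP^1$.

\section{Relation with the results of \cite{kt}, \cite{tian}}\label{link}

The arithmetic input consists of two known results. The first is the criterion of \cite{tian}, which rests on \cite{kt}. It is proved there for varieties which are ``separably rationally connected in codimension one'', a class containing those which satisfy $(*)$.

\begin{theo}\label{criterion} (Koll\'ar--Tian, Tian) Let $X$ be a smooth projective variety of dimension $n$ over $\FF$ such that $\overline X$ satisfies $(*)$.

(a) If $A_1(\overline X)\otimes\Zl\rightarrow H^{2n-2}(\overline X,\Zl(n-1))$ is bijective, then $CH_1(X)\otimes\Zl$ maps onto the Galois invariants of $H^{2n-2}(\overline X,\Zl(n-1))$.

(b) If $H^{2n-3}(\overline X,\Zl(n-1))$ is supported in dimension at most $2$, then the image of (\ref{cl}) contains $H^1(\FF,H^{2n-3}(\overline X,\Zl(n-1)))$.
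\end{theo}

The second is found in \cite{saito} and \cite[Prop. 3.2]{ct}.

\begin{theo}\label{sct} (Saito, Colliot-Th\'el\`ene) Let $X$ be smooth and projective over $\FF$, and let $X\rightarrow C$ be a morphism onto a smooth projective curve, with smooth geometrically connected generic fiber $Y$. If (\ref{cl}) is surjective, then statement (i) of Corollary \ref{coro} holds for $Y$ and $\ell$.
\end{theo}

{\bf Proof of Theorem \ref{main} and Corollary \ref{coro}.} The Hochschild--Serre spectral sequence makes $H^{2n-2}(X,\Zl(n-1))$ an extension of the group of invariants in (a) by the group $H^1$ in (b). Theorem \ref{geom} supplies both assumptions, so (\ref{cl}) is surjective.

A regular projective model of $Y$ is smooth over $\FF$ and satisfies $(*)$ over $\overline\FF$. Theorem \ref{sct} therefore gives Corollary \ref{coro}, (i). If the $z_v$ have degree $1$, we get for each $\ell\neq p$ a zero-cycle of degree prime to $\ell$, which proves (ii). \cqfd

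\section{The separably rationally connected case}\label{src}

\subsection{A criterion for a class to have small support}

From now on $k$ is algebraically closed. We fix an isomorphism $\Zl(1)\cong\Zl$ and put $\Lambda=\mathbb Q_\ell/\Zl$. For $Y$ separated of finite type over an algebraically closed field, let
$$H_i(Y)={\rm Hom}(H^i(Y,\Lambda),\Lambda),\qquad H_i^{BM}(Y)={\rm Hom}(H^i_c(Y,\Lambda),\Lambda).$$
These are finitely generated $\Zl$-modules, unchanged by extension of the algebraically closed ground field. They agree when $Y$ is proper, and $H_i^{BM}(Y)=H^{2d-i}(Y,\Zl)$ when $Y$ is smooth of dimension $d$.

Let $N_dH_i^{BM}(Y)$ be the submodule of classes coming from closed subsets of dimension $\leq d$. By Artin vanishing, $H_i^{BM}$ is zero for a smooth affine variety of dimension $>i$. Removing such open sets one at a time gives
\begin{equation}\label{artin}
H_i^{BM}(Y)=N_iH_i^{BM}(Y).
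\end{equation}

Let $Y$ be projective, and let $Z\subset M\times Y$ be a flat family of curves, with $M$ of finite type. The trace map for $Z\rightarrow M$ defines a cylinder map ${\rm cyl}:H_i(M)\rightarrow H_{i+2}(Y)$, compatible with base change. It factors through the homology of a finite union of components of the Hilbert scheme of $Y$. This union is projective, so (\ref{artin}) gives
\begin{equation}\label{cyl}
{\rm cyl}(H_i(M))\subset N_{i+1}H_{i+2}(Y).
\end{equation}

Let $K$ be an algebraic closure of the rational function field $k(j)$. Choose an elliptic curve over $k(j)$ with invariant $j$ and multiplicative reduction at infinity, and let $E$ be its extension to $K$. We call {\it cusp} a valuation ring $\mathcal O$ of $K$ containing $k$ but not $j$. It is strictly henselian with residue field $k$.

Let $\Sigma=L_1\cup L_2$ be the nodal curve obtained from two copies of $\PP^1$ by gluing $0$ to $0$ and $\infty$ to $\infty$. Over $S={\rm Spec}\,\mathcal O$, the curve $E$ has a flat projective model $\mathcal E$ with special fiber $\Sigma$, namely the pull-back of the minimal regular model over $k(\sqrt j)$. The group scheme $G={\rm Pic}^0(\mathcal E/S)$ is smooth, with fibers $E$ and $\Gm$.

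Let $\epsilon:{\rm Spec}\,K\rightarrow S$ be the generic point. Since $K$ is algebraically closed, $R\epsilon_*A=A$ for every constant torsion sheaf $A$. By smooth base change, any smooth $S$-scheme $\mathcal Y$ of finite type thus satisfies
\begin{equation}\label{sbc}
H^*(\mathcal Y,A)\cong H^*(\mathcal Y_K,A),\qquad A=\mathbb Z/\ell^m,\ \Zl,\ \Lambda.
\end{equation}
In particular each cusp defines a map
$${\rm sp}_{\mathcal O}:H^1(E,\Zl)=H^1(G,\Zl)\longrightarrow H^1(\Gm,\Zl)=\Zl.$$
It is dual to the inclusion of the direct summand $T_\ell\Gm\subset T_\ell E$, hence surjective. The group ${\rm Aut}(K/k(j))$ permutes the cusps, and acts irreducibly on $E[\ell]$ by Igusa's theorem \cite{igusa}. Therefore {\it the maps ${\rm sp}_{\mathcal O}$ generate the dual of $H^1(E,\Zl)$}.

The next lemma is Gabber's argument \cite{gabber}, applied to supports of any dimension.

\begin{lemm}\label{gabber} Let $U$ be a smooth $k$-variety and let $\xi\in N_dH^{BM}_{i+1}(E\times U_K)$. The K\"unneth component $\xi_1$ of $\xi$ in $H_1(E)\otimes H_i^{BM}(U)$ belongs to $H_1(E)\otimes N_{d-1}H_i^{BM}(U)$.
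\end{lemm}

{\bf Proof.} We view $\xi$ as a cohomology class vanishing outside a closed set $W$ of dimension $\leq d$, and identify $H_1(E)$ with $H^1(E,\Zl)$. Fix a cusp. The set $W$ is defined over a finite extension of $k(j)$. Taking its closure over the corresponding discrete valuation ring, we extend it to a closed set $\mathcal W\subset G\times_kU$ whose special fiber $W_0$ has dimension $\leq d$.

By (\ref{sbc}), $\xi$ extends to $G\times_kU$, and the extension vanishes on the complement of $\mathcal W$. Its restriction $\xi_0$ to $\Gm\times U$ is thus supported on $W_0$. Consider the boundary map
$$\partial:H_{i+1}^{BM}(\Gm\times U)\longrightarrow H_i^{BM}(\{0\}\times U).$$
The class $\partial\xi_0$ is supported on $\overline{W_0}\setminus W_0$, where the closure is taken in $\mathbb A^1\times U$. This set has dimension $\leq d-1$. On the other hand $\partial\xi_0=\pm({\rm sp}_{\mathcal O}\otimes1)(\xi_1)$. Since the ${\rm sp}_{\mathcal O}$ generate the dual of $H^1(E,\Zl)$, the lemma follows. \cqfd

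We draw two consequences. In both, $X$ is any smooth projective $k$-variety.

\begin{prop}\label{small} Let $T$ be a $k$-variety and $g:T\times\Sigma\rightarrow X$ a morphism which is constant on $T\times\{0\}$. Assume that $H^1(\Sigma,g_t^*T_X)=0$ for all $t\in T$. Then
$$g_*H_i(T\times\Sigma)\subset N_{i-1}H_i(X)\qquad\text{for } i\geq2.$$
\end{prop}

{\bf Proof.} We use the K\"unneth decomposition. The summand $H_i(T)\otimes H_0(\Sigma)$ maps to zero. For $H_{i-2}(T)\otimes H_2(\Sigma)$, apply (\ref{cyl}) to the graphs of the maps $g_t|_{L_1}$ and $g_t|_{L_2}$. There remains $H_{i-1}(T)\otimes H_1(\Sigma)$.

Fix a cusp. By assumption, the scheme ${\rm Mor}_S(\mathcal E,X_S)$ is smooth over $S$ at the points $g_t$. Let $\mathcal M$ be an open subscheme, smooth and of finite type over $S$, containing them. Let $ev:\mathcal M\times_S\mathcal E\rightarrow X$ be the evaluation.

We first look at the generic fiber. The graphs of the morphisms $E\rightarrow X_K$ form a flat family of curves in $E\times X_K$. For $m\in H_{i-1}(\mathcal M_K)$, the class ${\rm cyl}(m)$ lies in $N_iH_{i+1}(E\times X_K)$ by (\ref{cyl}). If $e_1,e_2$ is a symplectic basis of $H_1(E)$, its component in $H_1(E)\otimes H_i(X)$ is
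$$\pm\big(e_1\otimes ev_*(m\times e_2)-e_2\otimes ev_*(m\times e_1)\big).$$
Lemma \ref{gabber} thus gives
\begin{equation}\label{generic}
ev_*\big(H_{i-1}(\mathcal M_K)\otimes H_1(E)\big)\subset N_{i-1}H_i(X).
\end{equation}

We now pass to the special fiber. Let $q:\mathcal E\rightarrow S$ be the projection and let $e\in H_1(E)$. As $\Lambda$ is an injective group, $e$ defines a morphism $R\Gamma(E,\Lambda)\rightarrow\Lambda[-1]$, and by adjunction a morphism
$$Rq_*\Lambda\longrightarrow R\epsilon_*\Lambda[-1]=\Lambda[-1]$$
on $S$. Pulling back to $\mathcal M$ and using proper base change, we get a map
$$H^i(\mathcal M\times_S\mathcal E,\Lambda)\longrightarrow H^{i-1}(\mathcal M,\Lambda),\qquad \beta\mapsto\beta/e.$$
On the generic fiber it is the slant product with $e$. On the special fiber it is the slant product with the image of $e$ under the surjective specialization map $H_1(E)\rightarrow H_1(\Sigma)$.

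Let $\alpha\in H^i(X,\Lambda)$ be orthogonal to $N_{i-1}H_i(X)$. By (\ref{generic}), $ev^*\alpha/e$ vanishes on $\mathcal M_K$. By (\ref{sbc}) it vanishes on $\mathcal M$, hence on $T$. So $\alpha$ is orthogonal to $g_*(H_{i-1}(T)\otimes H_1(\Sigma))$, and we conclude by Pontryagin duality. \cqfd

For the second consequence, let $R\subset X$ be a possibly reducible curve. The module $H_2(R)$ is free on the components of $R$, so it maps to $A_1(X)\otimes\Zl$. Let $M$ be a $K$-scheme of finite type parameterizing a flat family of curves in $E\times X_K$. Let $M'\rightarrow M$ be a morphism of finite type such that the curves parameterized by $M'$ are supported in $E\times R_K$. Taking a K\"unneth component of ${\rm cyl}:H_1(M')\rightarrow H_3(E\times R_K)$, we obtain
$$\theta:H_1(M')\longrightarrow H_1(E)\otimes_{\Zl} H_2(R)\longrightarrow H_1(E)\otimes_{\mathbb Z} A_1(X).$$

\begin{prop}\label{relative} The map $\theta$ vanishes on the kernel of $H_1(M')\rightarrow H_1(M)$.
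\end{prop}

{\bf Proof.} We may replace $M$ by a finite union of components of the Hilbert scheme, and $M'$ by the closed subset of curves supported in $E\times R_K$. An element $m$ of the kernel is then the boundary of a class in $H_2^{BM}(M\setminus M')$. By (\ref{artin}), $m$ vanishes in $H_1(M'\cup M_2)$ for some closed $M_2\subset M$ of dimension $\leq2$. Hence ${\rm cyl}(m)$ vanishes in $H_3((E\times R_K)\cup W)$, where $W$, of dimension $\leq3$, is swept out by the curves in $M_2$.

Put $U=X\setminus R$. We have shown that ${\rm cyl}(m)$ is the boundary of a class in $N_3H_4^{BM}(E\times U_K)$. By Lemma \ref{gabber}, its component in $H_1(E)\otimes H_2(R)$ belongs to $H_1(E)\otimes\partial N_2H_3^{BM}(U)$.

It remains to see that $\partial N_2H_3^{BM}(U)$ maps to zero in $A_1(X)\otimes\Zl$. This goes back to \cite{bloch}, and we recall the argument. Let $w\in H_3^{BM}(Y\setminus R)$, with $Y\supset R$ a closed surface in $X$. Choose a smooth dense open set $Y^0\subset Y\setminus R$ and a desingularization $\widetilde Y\rightarrow Y$ which is an isomorphism over $Y^0$. The boundary of $w|_{Y^0}$ in $H_2(\widetilde Y\setminus Y^0)$ is a divisor with $\Zl$-coefficients, whose push-forward is $\partial w$. This divisor is homologous to zero on $\widetilde Y$, so it vanishes in ${\rm NS}(\widetilde Y)\otimes\Zl$. \cqfd

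\subsection{Spaces of paths}

In the rest of this section, $X$ is smooth, projective and separably rationally connected, of positive dimension. A morphism $g:\PP^1\rightarrow X$ is {\it very free} if $g^*T_X$ is ample. Any two points of $X$ lie on a very free curve \cite[IV.3.9]{kollar}, and $X$ is simply connected by a theorem of Koll\'ar (see \cite{debarre}).

\begin{Defi} A morphism of varieties $f:P\rightarrow X$ is good if it is smooth and surjective, with geometrically irreducible generic fiber.
\end{Defi}

A {\it family based at} $x\in X$ is a connected component $V$ of the scheme of very free morphisms $g$ with $g(0)=x$. The map $f_V:V\rightarrow X$, $g\mapsto g(\infty)$, is smooth. Reparameterization identifies the evaluation $V\times(\PP^1\setminus\{0\})\rightarrow X$ with the composite $V\times\mathbb A^1\rightarrow V\rightarrow X$.

A {\it tree based at} $x$ is a morphism $g$ from a connected nodal curve of genus $0$, with a smooth marked point sent to $x$, whose components are very free or contracted, and not all contracted. Trees are points of the stack of such pointed maps with $g^*T_X$ globally generated. This stack and its universal curve are smooth.

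Let $t_0$ be the marked point of a tree and $t$ another smooth point, lying on a very free component. Then $H^1(g^*T_X(-t_0-t))=0$. So the tree deforms to a very free curve, keeping the images of $t_0$ and $t$ fixed. By smoothness of the stack, all its very free deformations lie in one family $V$. We say that the tree {\it belongs to} $V$, and we note that $g(t)\in f_V(V)$.

Joining curves of $V$ and $W$ at their base points, through a contracted component carrying the marked point, gives trees belonging to a family $V+W$. This sum is commutative and associative. By the previous remark, the image of $f_{V+W}$ contains those of $f_V$ and $f_W$, and these open sets cover $X$ as $V$ varies. So for every $x$, there is a family $W$ based at $x$ with $f_W$ surjective.

The following lemma is essentially due to Koll\'ar \cite{kollarpi}. We include a proof valid in any characteristic.

\begin{lemm}\label{connected} For every $x\in X$, there is a family $V_0$ based at $x$ such that $f_{V_0+W}$ is good for all families $W$ based at $x$.
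\end{lemm}

{\bf Proof.} Let $X_V$ be the normalization of $X$ in the algebraic closure of $k(X)$ in $k(V\times\PP^1)$. The cover $X_V\rightarrow X$ is finite and separable. It has degree $1$ exactly when the generic fiber of $f_V$ is geometrically irreducible. The evaluation map lifts to $X_V$, and $V\times\{0\}$ goes to a single point. Since the universal curve over the stack is normal, all trees belonging to $V$ lift to $X_V$, compatibly in families.

Suppose that we obtain trees belonging to $V'$ by attaching a variable member of $V$, at its base point, to a fixed curve. Their lifts give a map $V\times\PP^1\rightarrow X_{V'}$, hence a surjective morphism
\begin{equation}\label{covers}
X_V\longrightarrow X_{V'}
\end{equation}
over $X$. This applies in particular to $V'=V+W$. It is therefore enough to find a family based at $x$ with $X_V=X$, and to add to it a family $W$ with $f_W$ surjective.

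Let $X'=X_V$ have minimal degree $\delta$ among all families and all base points. Join the base point of $V$ to any given point by a very free curve. By (\ref{covers}) and minimality, the cover $X'$ is then attained by a family based at that point. So we only have to show that $\delta=1$, and we may assume that $X'$ is \'etale over the base point of $V$.

Let $y\in X$ be general, and choose $W$ based at $y$ with $f_W$ surjective. Let $y'$ be one of the $\delta$ points of $X'$ over $y$. It lies on the lift of some curve $g_1\in V$. Join a variable $g\in V$ to $g_1$ at the base point, and attach a variable $h\in W$ to $g_1$ at a point which lifts to $y'$. These trees belong to one family $V'$, and (\ref{covers}) identifies $X_{V'}$ with $X'$.

The lift of such a tree restricts to the given lift of $g$. It restricts to the given lift of $g_1$ too, because a lift is determined by its value at the base point, where $X'$ is \'etale. Thus $W\times\PP^1\rightarrow X$ has a lift to $X'$ sending $W\times\{0\}$ to $y'$.

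Varying $y'$, we get $\delta$ distinct lifts. The pull-back of $X'$ by the smooth surjective map $W\times(\PP^1\setminus\{0\})\rightarrow X$ is normal and has $\delta$ distinct sections, so it is a trivial cover. Hence $X'\rightarrow X$ is \'etale, and $\delta=1$. \cqfd

For a morphism $f:P\rightarrow X$, let $H^i(f)$ be the relative cohomology with coefficients in $\Lambda$, so that $H^i(f)\rightarrow H^i(X,\Lambda)\rightarrow H^i(P,\Lambda)$ is exact.

\begin{lemm}\label{descent} Let $f:P\rightarrow X$ be good, let $\mathcal F=R^1f_*\Lambda$, and let $p_1,p_2:P\times_XP\rightarrow P$ be the projections.

(i) The adjunction map $\mathcal F\rightarrow f_*f^*\mathcal F$ is an isomorphism.

(ii) The pull-back $H^i(f)\rightarrow H^i(p_2)$ by $(p_1,f)$ is injective for $i\leq3$.
\end{lemm}

{\bf Proof.} (i) Let $X_{(x)}$ be a strict henselization of $X$, with generic point $\eta$. We first check that the specialization map
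$$\mathcal F_{\overline x}=H^1(P\times_XX_{(x)},\Lambda)\longrightarrow H^1(P_{\overline\eta},\Lambda)=\mathcal F_{\overline\eta}$$
is injective. On $P_\eta$, a class in the kernel is pulled back from $\eta$, since $P_{\overline\eta}$ is connected. Now $f$ has a section over $X_{(x)}$, along which the class is zero. So the class vanishes on $P_\eta$, and then everywhere by normality.

Let $X'\rightarrow X$ be \'etale with $X'$ connected, and let $s$ be a section of $f^*\mathcal F$ over $P'=P\times_XX'$. The variety $P'\times_{X'}P'$ is smooth and irreducible. The sections $p_1^*s$ and $p_2^*s$ agree at its generic point, because $f^*\mathcal F$ is constant on the connected scheme $P_{\overline\eta}$. By the injectivity above they agree everywhere. So $s$ descends, uniquely, to $X'$.

(ii) We have $f_*\Lambda=\Lambda$, so $H^i(f)=H^{i-1}(X,\mathcal K)$ with $\mathcal K=\tau_{\geq1}Rf_*\Lambda$. By smooth base change, $H^i(p_2)=H^{i-1}(P,f^*\mathcal K)$. There is an equality $H^1(X,\mathcal K)=H^0(X,\mathcal F)$ and an exact sequence
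$$0\rightarrow H^1(X,\mathcal F)\rightarrow H^2(X,\mathcal K)\rightarrow H^0(X,R^2f_*\Lambda),$$
and likewise on $P$. The map $f^*$ is injective on the groups $H^0$ since $f$ is surjective. It is injective on $H^1(X,\mathcal F)$ by (i) and the Leray spectral sequence. \cqfd

\subsection{Sweeping out the homology by loops}

By Lemma \ref{connected}, we can choose a family $V$ based at a point $x$ such that $f=f_V$ is good. Let $\Omega=V\times_XV$. A point of $\Omega$ is a pair of curves which agree at $0$ and at $\infty$, so there is an evaluation map $g:\Omega\times\Sigma\rightarrow X$.

\begin{prop}\label{sweep} The map $g_*:H_i(\Omega\times\Sigma)\rightarrow H_i(X)$ is surjective for $i=2,3$.
\end{prop}

{\bf Proof.} We show that $g^*$ is injective on $H^i(X,\Lambda)$. We compute cohomology with the Godement complexes $C^*(Y)$ attached to the $k$-points of $Y$; they are strictly functorial in $Y$. The group $H^i(f)$ is computed by pairs $(a,b)\in C^i(X)\oplus C^{i-1}(V)$, with $d(a,b)=(da,f^*a-db)$.

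Let $a\in C^i(X)$ be a cocycle whose class is killed by $g^*$. We may assume that $a$ restricts to zero in $C^i(\{x\})$. Write $g^*a=dw$. Let $F:V\times\PP^1\rightarrow X$ be the evaluation. Restricting to the diagonal $V\subset\Omega$ and to $L_1$, we find a cochain $v$ with $F^*a=dv$. Put
$$b=v|_{V\times\{\infty\}}-v|_{V\times\{0\}}\in C^{i-1}(V).$$
Then $db=f^*a$, so $(a,b)$ defines a class in $H^i(f)$.

For $r=1,2$, the cochain $z_r=w|_{\Omega\times L_r}-(p_r\times1)^*v$ is a cocycle on $\Omega\times\PP^1$. Its restrictions to $\Omega\times\{0\}$ and $\Omega\times\{\infty\}$ are therefore cohomologous. In the restrictions of $z_1-z_2$ the terms in $w$ cancel, since $L_1$ and $L_2$ are glued at $0$ and $\infty$. We conclude that $p_2^*b-p_1^*b=dc$ for some cochain $c$ on $\Omega$.

The image of $(a,b)$ in the relative complex of $p_2$ is then $(f^*a,p_1^*b)=d(b,c)$. By Lemma \ref{descent}, (ii), the class of $(a,b)$ is zero, hence so is the class of $a$. \cqfd

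Both components of a loop $g_t$ are very free, so $H^1(\Sigma,g_t^*T_X)=0$. Propositions \ref{small} and \ref{sweep} now give
\begin{equation}\label{niveau}
H_2(X)=N_1H_2(X),\qquad H_3(X)=N_2H_3(X).
\end{equation}
This is the surjectivity in Theorem \ref{geom}, (i), together with statement (ii).

\subsection{Algebraic equivalence}

The injectivity in Theorem \ref{geom}, (i) will follow from the next result. We write $[r]$ for the cycle $r_*[\PP^1]$ and for its classes.

\begin{prop}\label{extend} Assume $\dim X\geq3$. Let $r_1,\ldots,r_s:\PP^1\rightarrow X$ be very free morphisms with $r_\nu(0)=x$, and let $\phi:A_1(X)\otimes\Zl\rightarrow\Lambda$ be $\Zl$-linear. There is a class $\alpha\in H^2(X,\Lambda)$ such that $\langle\alpha,[r_\nu]\rangle=\phi([r_\nu])$ for all $\nu$.
\end{prop}

Let us first finish the proof of the theorem. As $X$ is a retract of $X\times\PP^3$, we may assume $\dim X\geq3$. By Tian and Zong \cite{tz}, $CH_1(X)$ is generated by rational curves. After attaching very free teeth, any rational curve deforms to a very free one \cite[II.7.9--7.10]{kollar}. Hence any $z\in A_1(X)\otimes\Zl$ is a combination of very free curves $r_\nu$, and these can be deformed so that $r_\nu(0)$ is the same general point $x$. If $z$ is homologous to zero, Proposition \ref{extend} gives $\phi(z)=0$ for every $\phi$, so $z=0$.

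\medskip

{\bf Proof of Proposition \ref{extend}.} We proceed in three steps.

\medskip

{\it Step 1. A space of paths containing paths along each $r_\nu$.} Let $Q$ be the variety of morphisms $\varphi:\PP^1\rightarrow\PP^1$ of degree $3$ with $\varphi(0)=\varphi(1)=0$. Write $\varphi=A/B$, with $A,B$ polynomials of degree $\leq3$ and $B(0)=1$. The coefficients of $t^3$ in $A$ and $B$ define a smooth map
$$\tau:Q\longrightarrow\mathbb A^2\setminus\{0\}.$$
Its composite with the projection to $\PP^1$ is the smooth surjective map $f_Q:\varphi\mapsto\varphi(\infty)$.

Let $W_\nu$ be the family containing the curves $r_\nu\circ\varphi$, for all $\varphi$ of degree $3$ with $\varphi(0)=0$. With $V_0$ as in Lemma \ref{connected}, put
$$V=V_0+V_0+\sum_\mu W_\mu,\qquad V_\nu=V_0+V_0+\sum_{\mu\neq\nu}W_\mu.$$
Since $V_\nu$ is a sum of at least two families, its general member $g$ satisfies $H^1(g^*T_X(-3))=0$ by semicontinuity. As $\dim X\geq3$, it is an embedding \cite[II.3.14]{kollar}. Let $C_\nu\ni x$ be the image of one such member. For $\varphi\in Q$, consider the nodal curve
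$$Z_\nu(\varphi)={\rm Graph}(r_\nu\circ\varphi)\cup(\{1\}\times C_\nu)\subset\PP^1\times X.$$
As a tree in $X$, it belongs to $W_\nu+V_\nu=V$. To see this, let the attaching point $t$ move from $1$ to $0$, varying $\varphi$ so that $\varphi(0)=\varphi(t)=0$.

Consider, in the Hilbert scheme of $\PP^1\times X$, the connected nodal curves $Z$ of genus $0$ with the following properties: $Z$ contains $(0,x)$; it projects isomorphically to $\PP^1$ over a neighborhood of $\{0,\infty\}$; and $H^1(Z,N_Z(-0-\infty))=0$. They form a smooth scheme, in which $V$ is open. Let $P$ be the component containing $V$. Evaluation at $\infty$ is a smooth map $f:P\rightarrow X$ which extends $f_V$, so it is good.

The normal bundle of $Z_\nu(\varphi)$ is ample on the graph and globally generated on the tooth, so $Z_\nu(\varphi)$ has these properties. It can be smoothed in $\PP^1\times X$ keeping $(0,x)$ fixed, and the smoothings are graphs of members of $V$. We thus have morphisms
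$$Z_\nu:Q\longrightarrow P,\qquad f\circ Z_\nu=r_\nu\circ f_Q.$$

\medskip

{\it Step 2. A class on the space of loops.} Put $\Omega_P=P\times_XP$ and $\Omega_Q=Q\times_{\PP^1}Q$. Define $\rho:\Omega_Q\rightarrow\Gm$ by $\tau(\varphi_1)=\rho\cdot\tau(\varphi_2)$, and let $\kappa\in H^1(\Gm,\Zl)$ be the Kummer class. We claim that there is $c\in H^1(\Omega_P,\Lambda)$ such that
\begin{equation}\label{classc}
(Z_\nu\times Z_\nu)^*c=\phi([r_\nu])\,\rho^*\kappa\quad\text{in }H^1(\Omega_Q,\Lambda),\text{ for all }\nu.
\end{equation}

Fix a cusp. A point $(Z',Z'')$ of $\Omega_P$ gives a curve $Z'\cup Z''$ in $\Sigma\times X$. It is regularly embedded, being a graph near the nodes of $\Sigma$. Its normal bundle restricts to $N_{Z'}$ and $N_{Z''}$, and so has no $H^1$. Thus $\Omega_P$ maps to the special fiber of $\mathcal H$, the open set where the Hilbert scheme of $\mathcal E\times X$ over $S$, for the relevant Hilbert polynomial, is smooth over $S$.

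Choose sections $\sigma_1,\sigma_2$ of $\mathcal E\rightarrow S$ through the points $1\in L_1$ and $1\in L_2$. Let $\mathcal N$ be the $S$-scheme of morphisms $\varphi:\mathcal E\rightarrow\PP^1$ such that $\varphi(\sigma_1)=\varphi(\sigma_2)=0$ and such that
$$u(\varphi):=\varphi^*\mathcal O(1)(-3\sigma_1-3\sigma_2)$$
has degree $0$ on all components of the fibers. It is smooth over $S$, since $\varphi^*\mathcal O(2)(-\sigma_1-\sigma_2)$ has no $H^1$ on the fibers. We have a morphism $u:\mathcal N\rightarrow G$, and morphisms
$$h_\nu:\mathcal N\longrightarrow\mathcal H,\qquad \varphi\mapsto{\rm Graph}(r_\nu\circ\varphi)\cup(\sigma_1\times C_\nu)\cup(\sigma_2\times C_\nu).$$
These do take values in $\mathcal H$, because $(r_\nu\circ\varphi)^*T_X$ has no $H^1$ and the teeth are free.

Apply Proposition \ref{relative} with $M=\mathcal H_K$, with $M'$ the disjoint union of $s$ copies of $\mathcal N_K$ mapped by the $h_\nu$, and with $R$ the union of the curves $r_\nu(\PP^1)$ and $C_\nu$. Let us compute $\theta$. The teeth are constant and contribute nothing. For the family of graphs in $E\times\PP^1$, we compute the cylinder map $H_1(\mathcal N_K)\rightarrow H_3(E\times\PP^1)=H_1(E)$ by intersecting with $E\times\{\infty\}$. It is thus induced by the family of divisors $\varphi^*(\infty)$ on $E$, that is, by $u$. On the $\nu$-th copy we get, up to a sign independent of $\nu$,
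$$\theta(m)=u_*(m)\otimes[r_\nu].$$

Choose $\gamma\in H^1(G,\Zl)$ with ${\rm sp}_{\mathcal O}(\gamma)=\kappa$. The form $(\gamma\otimes\phi)\circ\theta:H_1(M')\rightarrow\Lambda$ factors through the image of $H_1(M')$ in $H_1(\mathcal H_K)$. Since $\Lambda$ is injective, it extends to $H_1(\mathcal H_K)$. Applying (\ref{sbc}) to $\mathcal H$ and to $\mathcal N$, we obtain $\widetilde c\in H^1(\mathcal H,\Lambda)$ with
$$h_\nu^*\widetilde c=\phi([r_\nu])\,u^*\gamma\quad\text{in }H^1(\mathcal N,\Lambda).$$

Finally, $\Omega_Q$ maps to the special fiber of $\mathcal N$, and on it $h_\nu$ is given by $Z_\nu\times Z_\nu$. For $\varphi=(\varphi_1,\varphi_2)\in\Omega_Q$, the bundle $\varphi^*\mathcal O(1)$ is obtained by gluing two copies of $\mathcal O(3)$ so that the sections $(A_1,B_1)$ and $(A_2,B_2)$ match. The gluing constant is $1$ at $0$ and $\rho$ at $\infty$. So $u$ equals $\rho^{\pm1}$ on $\Omega_Q$, up to a constant factor. The pull-back of $\pm\widetilde c$ to $\Omega_P$ satisfies (\ref{classc}).

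\medskip

{\it Step 3. Transgression.} Let $\pi:T\rightarrow Y$ be any smooth surjective morphism. By smooth base change, a class $\beta\in H^1(T\times_YT,\Lambda)$ defines a section of $R^1p_{2*}\Lambda=\pi^*R^1\pi_*\Lambda$. Say that $\beta$ {\it transgresses to} $\alpha\in H^2(Y,\Lambda)$ if this section is $\pi^*\lambda$ for some $\lambda\in H^0(Y,R^1\pi_*\Lambda)$, and $\alpha=d_2\lambda$ in the Leray spectral sequence. We use this only for good morphisms, for which $\pi_*\Lambda=\Lambda$; note that $f_Q$ is good, its fibers being open in affine spaces. The section $\lambda$, hence the class $\alpha$, is unique. The relation is preserved by pull-back along a commutative square of such morphisms.

By Lemma \ref{descent}, (i), the class $c$ transgresses to some $\alpha\in H^2(X,\Lambda)$. So the left side of (\ref{classc}) transgresses, for $f_Q$, to $r_\nu^*\alpha$.

For the $\Gm$-torsor $\mathbb A^2\setminus\{0\}\rightarrow\PP^1$, the Kummer class of the ratio of two points of a fiber transgresses to $\pm c_1(\mathcal O(1))$. Pulling back by $\tau$, we see that the right side of (\ref{classc}) transgresses to $\pm\phi([r_\nu])\,c_1(\mathcal O(1))$. The sign does not depend on $\nu$, so one of the classes $\pm\alpha$ has the required property. \cqfd

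\section{Fibrations over a curve}\label{fib}

Let $\pi:X\rightarrow C$ be as in the second case of $(*)$, with $\dim X\geq2$. By the theorem of de Jong and Starr \cite{djs}, a proper fibration over a curve with smooth separably rationally connected generic fiber has a section. We fix a section $\sigma$ of $\pi$.

Let $\psi:C\rightarrow\PP^1$ be given by a general pencil in a complete linear system of large degree $e$. Then $\psi$ is separable, and each of its fibers has at most one multiple point, which is double. Moreover the critical values of $\pi$ lie in distinct reduced fibers of $\psi$. Indeed, the divisors to be avoided have codimension at least $2$ in the linear system.

We use the norm map ${\rm Hilb}^e(X)\rightarrow{\rm Sym}^eC$ to compactify the Weil restriction of $X$ along $\psi$:
$$H={\rm Hilb}^e(X)\times_{{\rm Sym}^eC}\PP^1.$$

\begin{lemm}\label{weil} There is a projective desingularization $X^+\rightarrow H$ which is an isomorphism away from the branch points of $\psi$. The variety $X^+$ is separably rationally connected.
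\end{lemm}

{\bf Proof.} Away from the branch points, $H$ is \'etale locally a fiber product of $e$ copies of $X$, of which at most one is not smooth over the base. So $H$ is smooth there.

Near a branch point, $H$ is \'etale locally smooth over the analogous subscheme $H_2\subset{\rm Hilb}^2(X)$ attached to the double point. Let $t$ be a local parameter of $C$ at this point, over which $\pi$ is smooth. The norm of $t$ is a local parameter of $\PP^1$. So $H_2$ is formally defined by an equation
$${\rm Tr}(t)=h({\rm Nm}(t)),\qquad h(0)=0.$$
This is smooth at a pair of distinct points, and also at a subscheme whose algebra is generated by $t$. Near any other subscheme, there is a coordinate $y$ along the fiber such that $y^2=ay+b$ and $t=cy+d$ on the universal subscheme. Here $a,b,c,d$ are part of a system of local coordinates of ${\rm Hilb}^2(X)$, and the equation reads
$$ac+2d=h(d^2+acd-bc^2).$$
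It is smooth if ${\rm char}\,k\neq2$. In characteristic $2$, we have $h\neq0$ as $\psi$ is separable. Changing $a$ by terms of order $\geq2$ puts the equation in the form $ac=h(d^2)$. This is the product of a singularity $A_{2r-1}$ with a smooth germ, and successive blow-ups of the reduced singular locus resolve it. This gives $X^+$.

The geometric generic fiber of $X^+\rightarrow\PP^1$ is a product of separably rationally connected varieties. By \cite{djs} there is a section. Attaching very free curves in the fibers and smoothing, we get a section with ample normal bundle (see \cite[IV.6]{kollar}). It is a very free curve in $X^+$. \cqfd

{\bf End of the proof of Theorem \ref{geom}.} For $Y$ smooth and projective, let $D(Y)$ be the direct sum of the kernel of $A_1(Y)\otimes\Zl\rightarrow H_2(Y)$, its cokernel, and $H_3(Y)/N_2H_3(Y)$. We have to show that $D(X)=0$. We know that $D(C)=0$, and that $D(X^+)=0$ by section \ref{src}.

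A correspondence $\Gamma\in CH_{\dim Y}(Y\times Y')$ induces a map $D(Y)\rightarrow D(Y')$, compatibly with composition. For the third summand, move $\Gamma$ so that it meets $Y_0\times Y'$ properly, where $Y_0\subset Y$ is a surface supporting the given class.

Let $\Gamma$ be the correspondence from $X^+$ to $X$ given by the universal subscheme. Let $\Phi\subset X$ be the preimage of the branch points of $\psi$; it is a disjoint union of smooth fibers of $\pi$. Define
$$\iota:X\setminus\Phi\longrightarrow X^+,\qquad y\mapsto\{y\}\cup\{\sigma(c)\,:\,\psi(c)=\psi(\pi(y)),\ c\neq\pi(y)\},$$
and let $\Gamma'$ be the closure of its graph. Over $X\setminus\Phi$, the correspondence $\Gamma\circ\Gamma'$ is the sum of the diagonal and of a cycle supported on $(X\setminus\Phi)\times\sigma(C)$. The localization sequence gives
$$\Delta_X=\Gamma\circ\Gamma'+\Gamma_1+\Gamma_2\quad\text{in }CH_n(X\times X),$$
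with $\Gamma_1$ supported on $X\times\sigma(C)$ and $\Gamma_2$ supported on $\Phi\times X$.

The first two terms act on $D(X)$ through $D(X^+)$ and $D(C)$, hence by zero. The action of $\Gamma_2$ is the restriction to the smooth divisor $\Phi$, followed by a correspondence which raises dimensions by one. We have $A_0(\Phi)\otimes\Zl=H_0(\Phi)$, and $H_1(\Phi)=N_1H_1(\Phi)$ by (\ref{artin}). So $\Gamma_2$ also acts by zero on $D(X)$. The identity of $D(X)$ is thus zero. \cqfd

\end{document}
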